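\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sC}{\mathcal C}
\newcommand{\sG}{\mathcal G}
\newcommand{\sM}{\mathcal M}
\newcommand{\sB}{\mathcal B}
\newcommand{\BB}{\mathbb B}
\newcommand{\e}{\varepsilon}
\newcommand{\ec}{\mathsf e}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{Voronoi approximation to Liouville Brownian motions\\ in dimension three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
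\maketitle

\begin{abstract}
We study the random walk on the Voronoi tessellation of a Poisson process whose intensity is a Gaussian multiplicative chaos on $\R^d$, $d\geq3$, with parameter $\gamma\in(0,\sqrt{2d})$. Bertacco and Gwynne predicted that it converges to Liouville Brownian motion. We prove this for $\gamma<\gamma_*:=\sqrt{2d+2}-\sqrt2$, and for $\gamma=\gamma_*$ when $d\geq4$. For $\gamma>\gamma_*$ we show that the prediction fails under every deterministic time scaling, and we compute the exponent of the exit time. With suitable scale-invariant holding times, convergence holds for every $\gamma$.
\end{abstract}

\tableofcontents

\section{Introduction and Main Results}

Liouville Brownian motion is the time change of Brownian motion by a Gaussian multiplicative chaos. It was constructed in the plane in \cite{Be,GRV}, and in higher dimensions in \cite{DHKS,BG}. Let $d\geq3$. Let $h$ be the centered Gaussian field on $\R^d$ with covariance $-\log|x-y|$ on test functions of mean zero, normalized to have average zero on the unit sphere. Denote its spherical averages by $h_r(x)$. For $\beta\in(0,\sqrt{2d})$ its chaos is $\mu_\beta(dx):=\lim_{r\downarrow0}r^{\beta^2/2}e^{\beta h_r(x)}dx$. Fix $\gamma\in(0,\sqrt{2d})$ and set
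\[
Q:=\frac d\gamma+\frac\gamma2,\qquad \alpha:=Q-\sqrt{Q^2-4}.
\]
Since $Q>\sqrt{2d}\geq\sqrt6$, we have
\begin{equation}\label{e:par}
\alpha Q-\alpha^2/2=2,\qquad \gamma Q-\gamma^2/2=d,\qquad 0<\alpha<\gamma<Q,\qquad \alpha^2<2 .
\end{equation}
Let $W$ be a standard Brownian motion started at $z\in\R^d$, and let $F$ be its positive continuous additive functional with Revuz measure $\mu_\alpha$. Almost surely, $F$ is a homeomorphism of $[0,\infty)$. The Liouville Brownian motion of the geometry with volume measure $\mu_\gamma$ is $Z_t:=W_{F^{-1}(t)}$; see \cite{BG}. In contrast with the planar case, its speed measure $\mu_\alpha$ is singular with respect to the volume measure.

Our aim is to decide whether $Z$ is the scaling limit of the following walk. Given $h$, let $S=S_\lambda$ be a Poisson process with intensity $\lambda\mu_\gamma$. Let $\sC_x$ be the Euclidean Voronoi cell of $x\in S$, and let $x(p)$ be the point of $S$ nearest to $p\in\R^d$, with ties broken lexicographically. Put
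\[
a(x,y):=\frac{\operatorname{vol}_{d-1}(\sC_x\cap\sC_y)}{|x-y|},\qquad \pi(x):=\sum_{y\neq x}a(x,y).
\]
Let $\{X_n;n\geq0\}$ be the Markov chain on $S$ with transition probabilities $a(x,y)/\pi(x)$, started at $x(z)$.

Bou-Rabee and Gwynne \cite{BRG} proved that $X$ converges to Brownian motion modulo time parametrization as $\lambda\to\infty$. They asked for the scaling limit of the parametrized path \cite[Problem 1.5]{BRG}. Bertacco and Gwynne, in the list of open problems of \cite{BG}, predicted that the limit is $Z$. In the plane, convergence to Liouville Brownian motion is known for mated-CRT maps \cite{BeG,GMS} and for certain time-changed lattice walks \cite{Oo}; see \cite{OA} for recent preprints on FK--Ising and tree-weighted maps. Chen and Yu \cite{CY} approximate a general time-changed Brownian motion on $\R^d$ by walks with i.i.d.\ steps whose speed measure is a mollification of the target measure. For $X$, no result with the time parametrization seems to be known for any $d\geq3$.

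The answer depends on the exponent
\begin{equation}\label{e:kappa}
\kappa:=\theta Q-\frac{\theta^2}2-d=
\begin{cases} d-\gamma^2 &\hbox{if }\gamma^2\leq 2d/3,\\ Q^2/2-d &\hbox{if }\gamma^2\geq 2d/3,\end{cases}
\qquad\hbox{where }\theta:=Q\wedge2\gamma .
\end{equation}
It is positive and strictly decreasing in $\gamma$, and it equals $1$ at
\[
\gamma_*:=\sqrt{2d+2}-\sqrt2 .
\]
Note that $2d/3\leq\gamma_*^2<2d$, with equality on the left only for $d=3$.

We write $\Rightarrow$ for quenched convergence in probability as $\lambda\to\infty$. This means that the Prokhorov distance between the conditional law of the left side given $(h,S)$ and that of the right side given $h$ tends to $0$ in probability. Paths carry the Skorokhod topology.

\begin{thm}[Convergence up to the threshold]\label{T1}
Suppose that $\gamma<\gamma_*$, or that $d\geq4$ and $\gamma=\gamma_*$. There is a constant $c=c(d,\gamma)\in(0,\infty)$ such that for every $z\in\R^d$,
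\[
\{X_{\lfloor c\lambda^{\alpha/\gamma}t\rfloor};t\geq0\}\Rightarrow Z .
\]
\end{thm}

\begin{thm}[Trapping beyond the threshold]\label{T2}
Suppose that $\gamma\geq\gamma_*$. Fix $z\in\R^d$ and let $T_\lambda:=\min\{n:X_n\notin B(z,1/4)\}$.
\begin{enumerate}
\item[\rm(i)] Under the joint law of the environment and the walk, $\log T_\lambda/\log\lambda\to\alpha/(\gamma\kappa)$ in probability.
\item[\rm(ii)] If $\gamma>\gamma_*$, there are no constants $b_\lambda>0$ such that $\{X_{\lfloor b_\lambda t\rfloor};t\geq0\}\Rightarrow Z$.
\end{enumerate}
\end{thm}

The traps are very close pairs of points, and they can be removed by changing the holding times. Set
\[
r_x:=\dist(x,\partial\sC_x),\qquad R_x:=\max_{p\in\sC_x}|p-x|,\qquad \ec_x:=R_x/r_x .
\]
A \emph{weight of order} $\beta\geq0$ is a positive Borel function $\xi(x)$ of the polytope $\sC_x-x$ that is homogeneous of degree $d-2$ under dilations and satisfies $\xi(x)\leq CR_x^{d-2}\ec_x^\beta$. Let $X^\xi$ be the continuous-time walk that follows the path of $X$ and waits at $x$ for an exponential time of mean $\xi(x)/\pi(x)$.

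\begin{thm}[Convergence with general holding times]\label{T3}
Let $\gamma\in(0,\sqrt{2d})$ and let $\xi$ be a weight of order $\beta$. Suppose that $\beta<\kappa$, or that $\beta=\kappa$ and $\gamma^2>2d/3$. There is a constant $c\in(0,\infty)$ such that $\{X^\xi_{c\lambda^{\alpha/\gamma}t};t\geq0\}\Rightarrow Z$ for every $z\in\R^d$.
\end{thm}

\begin{remark}\rm
\begin{enumerate}
\item[(i)] The weight $\xi(x)=|\sC_x|^{1-2/d}$ has order $0$. Hence for \emph{every} $\gamma\in(0,\sqrt{2d})$, the process $Z$ is a limit of walks whose holding times depend only on the shapes of the cells.
\item[(ii)] Theorems \ref{T1} and \ref{T2} decide the prediction of \cite{BG} for all $d\geq3$ and all $\gamma$, except for the single pair $(d,\gamma)=(3,\sqrt2)$. There we obtain only the exponent of the time scale, which is $\alpha/\gamma$.
\item[(iii)] We do not identify the limit for $\gamma>\gamma_*$. The analogy with heavy-tailed i.i.d.\ conductances \cite{BC} suggests a time change of $Z$ by an inverse $\kappa$-stable subordinator.
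\end{enumerate}
\end{remark}

We now describe the ideas of the proofs and where they come from.
\begin{enumerate}
\item[(i)] We start from an idea of Chen and Yu \cite[Lemmas 3.2 and 3.5]{CY}. The energy of a walk controls a function once it is mollified at the step size, and the mollifier can be moved by duality onto the speed measure. A singular time change can then be handled by energy estimates alone. Here the step size varies by powers of $\lambda$ from place to place, so we use a multiscale version of this duality (Lemma \ref{L:moll}). It needs no Green function bounds and no regularity of the cells. To start from a single point we use a Nash inequality that is valid only above the mesh size, as in \cite[Lemma 4.15]{CY}.
\item[(ii)] The speed measure $\sum_x\pi(x)\delta_x$ is not a mollification of $\mu_\alpha$, and its limit has to be found. We write it as an integral over scales and use a Gaussian change of measure and a renewal argument. This is in the spirit of \cite{Ne} and of the proof of the Weyl law in \cite{BW}.
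\item[(iii)] We show that cells with $\ec_x>K$ carry a fraction at most of order $K^{-\kappa}$ of $\sum_xR_x^{d-2}$. The walk makes about $K$ steps at each visit to a pair of such cells, which explains the threshold $\kappa=1$. To prove that deep traps are actually visited, we apply the duality of (i) to a measure carried by the traps.
\end{enumerate}

Section \ref{S2} collects facts on the chaos and the tessellation. Section \ref{S3} gives a criterion for the convergence of additive functionals. Theorems \ref{T1} and \ref{T3} are proved in Section \ref{S4}, and Theorem \ref{T2} in Section \ref{S5}.

Throughout the paper,
\[
s:=\gamma^{-1}\log\lambda,\qquad v:=Q-\alpha,\qquad\hbox{so that }\lambda^{\alpha/\gamma}=e^{\alpha s},
\]
and $\lambda$ is large. For an integer $L\geq|z|+3$ we put $U:=(-L,L)^d$, $U_1:=[-L-1,L+1)^d$ and $U_2:=[-L-20,L+20]^d$. For a function or measure $\nu$, the function $\Pi_j\nu$ equals $\nu(q)/|q|$ on each dyadic cube $q$ of side $2^{-j}$. The positive constants $c,C$ may change from line to line. They are deterministic and do not depend on $\lambda$.

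\section{Preliminaries}\label{S2}

\subsection{Some basics of Gaussian multiplicative chaos}

See \cite{BP,RV} for the standard facts recalled here. Fix a radial function $0\leq\psi\in C_c^\infty(B(0,1/2))$ with $\int\psi^2=1$. Let $\mathcal W$ be a white noise on $\R^d\times\R$. Let $\sF$ be the $\sigma$-field it generates, and $\sF_t$ the one generated by its restriction to $\R^d\times[0,t]$. The field
\[
H_t(p):=\int_{\R^d\times[0,t]}e^{du/2}\psi(e^u(p-y))\,\mathcal W(dy,du)
\]
has covariance $k_t(p-p')$, where $k_t(p):=\int_0^t(\psi*\psi)(e^up)\,du$. We have
\begin{equation}\label{e:k}
k_t(0)=t,\qquad 0\leq k_t(p)\leq t\wedge\log_+(1/|p|),\qquad|\nabla k_t|\leq Ce^t .
\end{equation}
The scales $u<0$, with their value at the origin subtracted, give a smooth Gaussian field $g$. By comparing covariances, we may take $h=H_\infty+f$, where $f$ is $g$ plus a random constant. Let $M_\beta:=\lim_{t\to\infty}e^{\beta H_t-\beta^2t/2}dp$. Then $\mu_\beta$ is a deterministic multiple of $e^{\beta f}M_\beta$. These multiples only affect the constant $c$ in the theorems, so we take them to be $1$. We sample $S$ conditionally on $\sF$, and write
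\[
\rho_t:=e^{\alpha H_t-\alpha^2t/2},\qquad \Omega_N:=\{|f|\leq N\hbox{ on }U_2\}.
\]
Since $\P(\Omega_N)\to1$, it suffices to prove convergence in probability on each $\Omega_N$.

Let $\BB:=\overline{B(0,50)}$, and let $\|\cdot\|$ be the supremum norm on $\BB$. Define
\[
V_t(p):=s+H_t(p)-Qt,\qquad \zeta_{p,t}(y):=H_t(p+e^{-t}y)-H_t(p),\qquad \Lambda_{p,t}:=\lambda M_\gamma(p+e^{-t}\,\cdot\,).
\]
By \eqref{e:par} and the scale invariance of the noise,
\begin{equation}\label{e:scale}
\rho_t=e^{2t-\alpha s+\alpha V_t},\qquad \Lambda_{p,t}(dy)=e^{\gamma V_t(p)+\gamma\zeta_{p,t}(y)}M'_{p,t}(dy),
\end{equation}
where $M'_{p,t}$ is a copy of $M_\gamma$ independent of $\sF_t$. We use three further facts.
\begin{enumerate}
\item[(F1)] The restrictions of $(H_u-H_t)_{u\geq t}$ to sets at mutual distance more than $e^{-t}$ are independent, and independent of $\sF_t$.
\item[(F2)] For each $a\leq1$, possibly negative, $\E[M_\gamma(B(p,r))^a]\leq C_ar^{\gamma Qa-\gamma^2a^2/2}$ for $r\leq50$.
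\item[(F3)] The supremum of $|\zeta_{p,t}|$ on a fixed bounded set has Gaussian tails, uniformly in $p$ and $t$. Weighting $\P$ by $e^{\beta H_t(p')-\beta^2t/2}$ adds $\beta k_t(\cdot-p')$ to $H_t$ and to $H_\infty$, and so changes $\zeta_{p,t}$ by a bounded function on that set.
\end{enumerate}
The first part of (F3) holds because $\zeta_{p,t}(0)=0$ and $\operatorname{Var}(\zeta_{p,t}(y)-\zeta_{p,t}(y'))\leq C|y-y'|^2$.

By \eqref{e:k}, the second moments satisfy
\begin{equation}\label{e:L2}
\E\int_{U_1}(\Pi_j\rho_t)^2\leq\E\int_{U_1}(\Pi_jM_\alpha)^2\leq C2^{\alpha^2j}.
\end{equation}
Let $\nu$ be $M_\alpha$ or a positive multiple of $\mu_\alpha$, and let $F^\nu$ be the additive functional of $W$ with Revuz measure $\nu$. It is strictly increasing, because $\nu$ has a positive continuous density with respect to $\mu_\alpha$. By the Poincar\'e inequality, the $H^{-1}$ norm of $\1_{U_1}(\Pi_{j+1}-\Pi_j)\nu$ is at most $C2^{-j}\|\Pi_{j+1}\nu\|_{L^2(U_1)}$. As $\alpha^2<2$, \eqref{e:L2} shows that a.s.\ $\Pi_n\nu\to\nu$ locally in $H^{-1}$. When $W$ is started from Lebesgue measure, the $L^2$ distance between two additive functionals at time $t$ is at most $C_t$ times the $H^{-1}$ distance between their Revuz measures; see \cite[Chapter 5]{FOT}. Since $W_\delta$ has a bounded density, for $0<\delta<t$,
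\begin{equation}\label{e:clock}
\int_\delta^t\Pi_n\nu(W_u)\,du\to F^\nu_t-F^\nu_\delta\quad\hbox{in probability as }n\to\infty.
\end{equation}

\begin{lemma}\label{L:equiv}
For $z\in\R^d$ and $a\in\R$, the laws of $h(z+\cdot)+a$ restricted to $B(0,1/2)$ are all mutually absolutely continuous.
\end{lemma}

\begin{proof}
The field $h(z+\cdot)$ is the log-correlated field normalized on the unit sphere centered at $-z$. Choose $\varphi\in C_c^\infty(\R^d)$ equal to $1$ on $B(0,1/2)$ and with average zero on this sphere. Let $\mathsf N$ be an independent standard Gaussian variable. By the Cameron--Martin theorem, adding $\mathsf N\varphi$ does not change the null sets. So on $B(0,1/2)$ the law of $h(z+\cdot)+a$ is equivalent to that of $h(z+\cdot)+a+\mathsf N$. Modulo constants, the law of the latter field does not depend on $(z,a)$. Given the field modulo constants, its additive constant has a positive density. The lemma follows.
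\end{proof}

\subsection{Voronoi networks}

By scaling, $\mu_\gamma$ a.s.\ gives infinite mass to every open cone with apex $0$. Hence $S$ meets every half-space, and all cells are bounded polytopes. Let $\e:=\sup_{p\in U_2}\dist(p,S)$. For some $c>0$ the event
\[
\sG:=\{\e\leq\lambda^{-c},\hbox{ and }r_x\geq\lambda^{-1/c}\hbox{ for all }x\in S\cap U_1\}
\]
has probability tending to $1$. This follows from the polynomial upper and lower bounds on the masses of small balls; see \cite[Proposition 1.1 and Remark 1.2]{BRG}. On $\sG$, every cell that meets $U_1$ has $R_x\leq\e$ by convexity.

Write $m(x):=|\sC_x|$ and $\sC_{xy}:=\sC_x\cap\sC_y$. The outer normal of $\sC_x$ on $\sC_{xy}$ is $n_{xy}:=(y-x)/|y-x|$, so the divergence theorem gives
\begin{equation}\label{e:div}
\sum_ya(x,y)(y-x)=0,\qquad\sum_ya(x,y)|y-x|^2=2d\,m(x).
\end{equation}
Moreover $\pi(x)\leq\operatorname{vol}_{d-1}(\partial\sC_x)/(2r_x)\leq CR_x^{d-2}\ec_x$. Thus $\pi$ is a weight of order $1$.

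We identify a function $\varphi$ on $S$ with the function $\varphi(x(p))$ on $\R^d$, and set
\[
\sE(\varphi):=\frac12\sum_{\{x,y\}}a(x,y)(\varphi(x)-\varphi(y))^2,\qquad\sE_1(\varphi):=\sE(\varphi)+\|\varphi\|_2^2 .
\]
Let $Y$ be the associated $m$-symmetric walk, which jumps from $x$ to $y$ at rate $a(x,y)/(2m(x))$. Its jump chain is $X$. Let $\mathcal L$ be its generator, $\tau$ its exit time from $U$, and $P_x$ its law given the environment. Put $P_m:=\sum_{x\in S\cap U}m(x)P_x$. By symmetry,
\begin{equation}\label{e:sub}
P_m(Y_t=y,\ t<\tau)\leq m(y).
\end{equation}
For a locally integrable function $w$ on $\R^d$, let $\bar w(x)$ be its average on $\sC_x$, and let $A^w_t:=\int_0^t\bar w(Y_u)\,du$. All our estimates concern times before $\tau$, so the definition of a walk after a possible explosion plays no role.

\section{Convergence of additive functionals}\label{S3}

In this section we work on the event $\sG$.

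\subsection{Energy estimates}

For a function $w$ on $\R^d$ define
\begin{align*}
\|w\|_{-1}&:=\sup\Big\{\Big|\int\varphi w\Big|:\ \varphi=0\hbox{ on }S\setminus U,\ \sE_1(\varphi)\leq1\Big\},\\
\tn{w}&:=\inf\big\{\|w'\|_{L^1(U_1)}+\|w''\|_{-1}:\ w=w'+w''\big\}.
\end{align*}
Both depend only on the restriction of $w$ to $U_1$. For a cube $q$, define $\sE(\varphi;q)$ like $\sE(\varphi)$, with each face $\sC_{xy}$ replaced by its intersection with the interior of $q$. The next proof is the line-crossing argument of finite volume theory \cite{EGH}.

\begin{lemma}\label{L:PI}
Let $q$ be a cube of side $\ell$ with $\dist(q,S)\leq5\ell$, and let $\varphi_q$ be the average of $\varphi$ on $q$. Then $\int_q(\varphi-\varphi_q)^2\leq C\ell^2\sE(\varphi;q)$, where $C$ depends only on $d$.
\end{lemma}

\begin{proof}
Fix $\eta\in\R^d\setminus\{0\}$ and put $c_{xy}:=|(y-x)\cdot\eta|/|\eta|$. For a.e.\ $p$ with $p,p+\eta\in q$, the segment $[p,p+\eta]$ passes through cells $\sC_{x_0},\dots,\sC_{x_k}$ and crosses their common faces transversally. Each $(x_i-x_{i-1})\cdot\eta$ is positive, so $\sum_ic_{x_{i-1}x_i}\leq|x_k-x_0|\leq C\ell$. By the Cauchy--Schwarz inequality,
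\[
(\varphi(p+\eta)-\varphi(p))^2\leq C\ell\sum_i\frac{(\varphi(x_i)-\varphi(x_{i-1}))^2}{c_{x_{i-1}x_i}} .
\]
The points $p$ whose segment crosses $\sC_{xy}$ fill a volume of at most $\operatorname{vol}_{d-1}(\sC_{xy}\cap q^\circ)\,|\eta|\,c_{xy}/|x-y|$. So the integral of the left side in $p$ is at most $C\ell|\eta|\sE(\varphi;q)$. Now integrate over $\eta\in[-\ell,\ell]^d$ and divide by $2\ell^d$.
\end{proof}

\begin{lemma}\label{L:moll}
Let $w=\sum_{j=n}^Jw_j$, where $w_j\geq0$ vanishes outside $U_1$, and $\dist(p,S)\leq5\cdot2^{-j}$ whenever $w_j(p)>0$. Then
\[
\|w-\Pi_nw\|_{-1}\leq C\sum_{j=n}^J2^{-j}\big(\|w_j\|_2+\|\Pi_jw\|_2\big).
\]
\end{lemma}

\begin{proof}
Put $w_{>j}:=\sum_{i>j}w_i$. The operators $\Pi_j$ are nested orthogonal projections, so
\[
\int\varphi\,(w-\Pi_nw)=\sum_{j=n}^J\int(\varphi-\Pi_j\varphi)\,w_j+\sum_{j=n}^{J-1}\int(\varphi-\Pi_j\varphi)\,\Pi_{j+1}w_{>j}.
\]
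Lemma \ref{L:PI} applies to each cube of side $2^{-j}$ on which $w_j$ or $w_{>j}$ does not vanish. On the union of these cubes, the $L^2$ norm of $\varphi-\Pi_j\varphi$ is therefore at most $C2^{-j}\sE(\varphi)^{1/2}$. It remains to use $0\leq\Pi_{j+1}w_{>j}\leq\Pi_{j+1}w$.
\end{proof}

The following bound is of Kipnis--Varadhan type \cite{KV}.

\begin{lemma}\label{L:KV}
We have $E_m|A^w_{t\wedge\tau}|\leq t\|w\|_{L^1(U_1)}$ and $E_m[(A^w_{t\wedge\tau})^2]\leq C_t\|w\|_{-1}^2$.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{e:sub}. Let $\varphi$ solve $\varphi-\mathcal L\varphi=\bar w$ on $S\cap U$ and vanish elsewhere. Then $\sE_1(\varphi)=\int\varphi w$, so $\sE_1(\varphi)\leq\|w\|_{-1}^2$. By Dynkin's formula,
\[
A^w_{t\wedge\tau}=\int_0^{t\wedge\tau}\varphi(Y_u)\,du+\varphi(Y_0)-\varphi(Y_{t\wedge\tau})+\hbox{a martingale}.
\]
By \eqref{e:sub}, the martingale has second moment at most $2t\sE(\varphi)$ under $P_m$, and the other terms have total $L^2(P_m)$ norm at most $(t+2)\|\varphi\|_2$.
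\end{proof}

\begin{lemma}\label{L:Nash}
Let $p_t(x,y):=P_x(Y_t=y,\ t<\tau)/m(y)$. For each $\delta>0$ and all large $\lambda$, we have $\|p_\delta(x,\cdot)\|_2\leq C_\delta$ for all $x\in S\cap U$.
\end{lemma}

\begin{proof}
Let $J(t):=\|p_t(x,\cdot)\|_2^2$, so that $J'=-2\sE(p_t(x,\cdot))$ and $J(0)=1/m(x)\leq\lambda^C$. Suppose that $\e\leq2^{-j}\leq1$. Lemma \ref{L:PI} and the bound $\|\Pi_j\varphi\|_2^2\leq2^{jd}\|\varphi\|_1^2$ give $J\leq2^{jd}-C4^{-j}J'$. Hence
\[
J(t+t')\leq2^{jd}+J(t)\exp(-c4^jt').
\]
For the largest such $j$, the level $2^{jd+1}$ is reached by time $C\e^2\log\lambda$, which tends to $0$. After that, passing from $2^{(j+1)d+1}$ to $2^{jd+1}$ takes time at most $C4^{-j}$. These times are summable and $J$ is decreasing, which proves the lemma.
\end{proof}

Combining the last two lemmas with the Markov property at time $\delta$ and the Cauchy--Schwarz inequality, we get for $0<\delta<t$, $\eta>0$ and $x\in S\cap U$,
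\begin{equation}\label{e:AF}
P_x\big(|A^w_{t\wedge\tau}-A^w_{\delta\wedge\tau}|>\eta\big)\leq C_{\delta,t}\Big(\frac{\tn w}\eta+\frac{\tn w^2}{\eta^2}\Big)^{1/2}.
\end{equation}

\subsection{Convergence in the Skorokhod topology}

Let $\nu$ be $M_\alpha$ or a positive multiple of $\mu_\alpha$. The functions $w_\lambda$ below may depend on additional randomness, which we then count as part of the environment.

\begin{defn}
Random functions $w_\lambda\geq0$ \emph{converge in energy} to $\nu$ if for all $L$ and all $\eta>0$,
\[
\lim_{n\to\infty}\limsup_{\lambda\to\infty}\P\big(\tn{w_\lambda-\Pi_n\nu}>\eta\big)=0 .
\]
\end{defn}

\begin{prop}\label{P:AF}
Let $Y$ start at $x(z)$. Then $Y\Rightarrow W$. If $w_\lambda$ converges in energy to $\nu$, then for every $\delta>0$,
\[
\big(Y,\{A^{w_\lambda}_t-A^{w_\lambda}_\delta;t\geq\delta\}\big)\Rightarrow\big(W,\{F^\nu_t-F^\nu_\delta;t\geq\delta\}\big).
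\]
\end{prop}

\begin{proof}
By \eqref{e:div}, $Y_{\cdot\wedge\tau}$ is a martingale. Its jumps are at most $2\e$, and its predictable covariation is $\int_0^{t\wedge\tau}\Sigma(Y_u)\,du$, where
\[
\Sigma(x):=\frac1{2m(x)}\sum_ya(x,y)(y-x)(y-x)^{\mathsf T}
\]
is nonnegative definite with trace $d$. The divergence theorem for $p\mapsto p-x$ gives
\[
m(x)(I-\Sigma(x))=\sum_y\int_{\sC_{xy}}\Big(p-\frac{x+y}2\Big)n_{xy}^{\mathsf T}\,dp .
\]
The summand is antisymmetric in $(x,y)$ and has norm at most $\e\operatorname{vol}_{d-1}(\sC_{xy})$. Summation by parts and \eqref{e:div} yield $|\sum_x\varphi(x)m(x)(I-\Sigma(x))|\leq C\e\|\nabla\varphi\|_\infty$ for smooth $\varphi$ supported in $U_1$. Let $w$ be an entry of $I-\Sigma$. It is bounded, so the last estimate shows that $\|\Pi_nw\|_{L^2(U_1)}\to0$ as $\e\to0$, for each $n$. By Lemma \ref{L:PI}, $\|w\|_{-1}\leq C2^{-n}+\|\Pi_nw\|_{L^2(U_1)}$ when $2^{-n}\geq\e$. Thus $\|w\|_{-1}\to0$.

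Now \eqref{e:AF} and the bound $|A^w_{\delta\wedge\tau}|\leq C\delta$ show that the covariation differs from $(t\wedge\tau)I$ by a term that tends to $0$ in probability. Continue $Y$ after $\tau$ by an independent Brownian motion and apply the martingale central limit theorem \cite[Theorem 7.1.4]{EK}. Since $L$ is arbitrary, $Y\Rightarrow W$.

For fixed $n$, the function $\Pi_n\nu$ is a step function that does not depend on $\lambda$. Its average on $\sC_x$ equals its value at $x\in U$, unless $x$ is within $\e$ of the boundary of a cube. Brownian motion spends zero time on these boundaries. Hence $(Y,A^{\Pi_n\nu})\Rightarrow(W,\int_0^\cdot\Pi_n\nu(W_u)du)$. Apply \eqref{e:AF} to $w_\lambda-\Pi_n\nu$, use \eqref{e:clock}, and let $\lambda$, $n$ and $L$ tend to infinity in this order. This gives the joint convergence of $Y$ and of $A^{w_\lambda}_t-A^{w_\lambda}_\delta$ at finitely many times $t$. These processes are increasing and their limit is continuous, so the convergence is locally uniform.
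\end{proof}

\subsection{Individual starting points}

Lemma \ref{L:KV} controls the initial interval $[0,\delta]$ only when the starting point is distributed according to Lebesgue measure. The next lemma passes to a fixed starting point.

Let $\sigma_z$ be the exit time of $Y$ from $B(z,1/4)$. Let $\sM_z$ be the event that every point of $B(z,2/5)$ is within distance $1/100$ of $S$, so that $\P(\sM_z)\to1$. Consider events $\mathcal A_{\lambda,\delta}(z)$ for the walk started at $x(z)$. We call them \emph{local} if they are determined by the path $Y_{\cdot\wedge\sigma_z}-z$ and the shapes $\sC_x-x$ of the cells visited before $\sigma_z$, through a rule that does not depend on $z$.

\begin{lemma}\label{L:start}
Suppose that the events $\mathcal A_{\lambda,\delta}(z)$ are local. If
\[
\lim_{\delta\downarrow0}\limsup_{\lambda\to\infty}\int_{[0,1]^d}\E\big[P_{x(z)}(\mathcal A_{\lambda,\delta}(z))\big]dz=0,
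\]
then $\lim_{\delta\downarrow0}\limsup_{\lambda\to\infty}\E[P_{x(z)}(\mathcal A_{\lambda,\delta}(z))]=0$ for every $z\in\R^d$.
\end{lemma}

\begin{proof}
The event $\sM_z$, and on it the cells of the points in $B(z,1/4)$, are determined by $S\cap B(z,1/2)$. So $\E[P_{x(z)}(\mathcal A_{\lambda,\delta}(z))\1_{\sM_z}\,|\,\sF]$ is a function of the restriction of $h(z+\cdot)$ to $B(0,1/2)$. This function takes values in $[0,1]$ and does not depend on $z$. By Lemma \ref{L:equiv}, the law of the restriction for a given $z$ is absolutely continuous with respect to the average of these laws over $[0,1]^d$.
\end{proof}

\section{Approximation to Liouville Brownian motion}\label{S4}

In this section we show that the speed measure of $X^\xi$ converges in energy to a multiple of $\mu_\alpha$. In the first three subsections, $t$ and $u$ denote logarithmic scales. Put $I_s:=[s/(2v),2s/v]$.

\subsection{Renewal estimates}

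Let $b_t(y):=t-k_t(e^{-t}y)$. As $t\to\infty$, these functions increase uniformly on $\BB$ to a bounded function $b_\infty$.

\begin{lemma}\label{L:ren}
Let $\Phi$ be a continuous function on $\R\times C(\BB)$ with $0\leq\Phi(y,\zeta)\leq C(1\wedge e^{\gamma y})e^{C\|\zeta\|}$. For $p\in\R^d$, $u\geq0$ and $I\subset\R$, set
\[
\Theta_u(I):=\int_{I\cap[u+1,\infty)}e^{2t-\alpha s}\,\E\big[\Phi(V_t(p),\zeta_{p,t})\,\big|\,\sF_u\big]\,dt .
\]
Then $\Theta_u(\R)\leq C\rho_u(p)e^{C\|\zeta_{p,u}\|}$, with $C$ independent of $p$ and $u$. As $s\to\infty$ with $u$ fixed, almost surely $\Theta_u(\R\setminus I_s)\to0$ and $\Theta_u(I_s)\to c_\Phi\rho_u(p)$, where
\[
c_\Phi:=\frac1v\int_\R e^{-\alpha y}\,\E\,\Phi(y,g-\alpha b_\infty)\,dy .
\]
\end{lemma}

\begin{proof}
Write $t=u+t'$. The fields $H'_{t'}:=(H_{u+t'}-H_u)(p+e^{-u}\cdot)$ form a copy of $H$ independent of $\sF_u$. With the obvious notation,
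\begin{equation}\label{e:split}
V_t(p)=V_u(p)+H'_{t'}(0)-Qt',\qquad\zeta_{p,t}=\zeta_{p,u}(e^{-t'}\cdot)+\zeta'_{0,t'} .
\end{equation}
The covariance of $\zeta'_{0,t'}$ and $H'_{t'}(0)$ is $-b_{t'}$. Hence $\zeta^\perp_{t'}:=\zeta'_{0,t'}+b_{t'}H'_{t'}(0)/t'$ is independent of $H'_{t'}(0)$. Its norm has Gaussian tails uniformly in $t'\geq1$. It converges in law to $g$ in $C(\BB)$ as $t'\to\infty$, because $\zeta'_{0,t'}$ has the law of the part of $g$ that comes from the scales $[-t',0]$.

By \eqref{e:scale}, $e^{2t-\alpha s}=\rho_t(p)e^{-\alpha V_t(p)}$. We use $\rho_t(p)/\rho_u(p)$ as a change of measure. Let $\mathsf n_t$ be the centered Gaussian density with variance $t$, and put $\omega:=y-V_u(p)+vt'$. Then
\[
\frac{\Theta_u(I)}{\rho_u(p)}=\int_\R e^{-\alpha y}\int_{t'\geq1,\ u+t'\in I}\mathsf n_{t'}(\omega)\,
\E^\perp\Phi\Big(y,\ \zeta_{p,u}(e^{-t'}\cdot)+\zeta^\perp_{t'}-\Big(\alpha+\frac\omega{t'}\Big)b_{t'}\Big)\,dt'\,dy,
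\]
where $\E^\perp$ averages over $\zeta_{t'}^\perp$ only. For $t'\geq1$ we have $\mathsf n_{t'}(\omega)e^{C|\omega|/t'}\leq C'\mathsf n_{2t'}(\omega)$. So the full integrand is at most
\[
Ce^{C\|\zeta_{p,u}\|}\,e^{-\alpha y}(1\wedge e^{\gamma y})\,\mathsf n_{2t'}(\omega),
\]
and $e^{-\alpha y}(1\wedge e^{\gamma y})$ is integrable since $0<\alpha<\gamma$.

By the formula for the Green function of Brownian motion with drift, the measures $\mathsf n_{t'}(\omega)dt'$ and $\mathsf n_{2t'}(\omega)dt'$ on $(0,\infty)$ have mass at most $1/v$, with equality when $y\leq V_u(p)$. This gives the bound. For fixed $y$, as $s\to\infty$, both measures concentrate on $\{|vt'-s|\leq s^{2/3}\}$. On this set $t'\to\infty$, $\omega/t'\to0$ and $u+t'\in I_s$. The limits follow by dominated convergence.
\end{proof}

Call a function $\Gamma$ of a finite measure $\Lambda$ on $\BB$ \emph{admissible} if it is measurable, is continuous in total variation, and satisfies $0\leq\Gamma(\Lambda)\leq C(1\wedge\Lambda(\BB))$. Then Lemma \ref{L:ren} applies to $\Phi(y,\zeta):=\E\,\Gamma(e^{\gamma y+\gamma\zeta}M_\gamma)$, and we write $c(\Gamma):=c_\Phi$. A shift of $y$ shows that
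\begin{equation}\label{e:shift}
c\big(\Gamma(e^{\gamma a}\,\cdot\,)\big)=e^{\alpha a}c(\Gamma)\qquad\hbox{for }a\in\R .
\end{equation}

\begin{lemma}\label{L:LLN}
For admissible $\Gamma$, let $D_\Gamma(p):=\int_{I_s}e^{2t-\alpha s}\Gamma(\Lambda_{p,t})\,dt$. Then $\E D_\Gamma(p)\leq C$, and
\begin{equation}\label{e:two}
\E[D_\Gamma(p)D_\Gamma(p')]\leq C|p-p'|^{-\alpha^2}+Ce^{-\alpha s}|p-p'|^{-2}\qquad\hbox{for }p,p'\in U_1.
\end{equation}
Moreover, $\int_qD_\Gamma\to c(\Gamma)M_\alpha(q)$ in $L^2(\P)$ for every cube $q$.
\end{lemma}

\begin{proof}
The first bound is Lemma \ref{L:ren} with $u=0$. For $p\neq p'$ take $u:=\log_+(200/|p-p'|)$, and split the integrals that define $D_\Gamma(p)$ and $D_\Gamma(p')$ at $t=u+1$. The parts with $t\leq u+1$ are at most $Ce^{2u-\alpha s}$. They produce the second term in \eqref{e:two}. By (F1), the two remaining parts are independent given $\sF_u$. By Lemma \ref{L:ren} and (F3), the mean of their product is at most
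\[
C\,\E\big[\rho_u(p)\rho_u(p')e^{C\|\zeta_{p,u}\|+C\|\zeta_{p',u}\|}\big]\leq Ce^{\alpha^2u}.
\]
This proves \eqref{e:two}.

For large $s$ the parts with $t\leq u+1$ vanish. So Lemma \ref{L:ren} and dominated convergence give
\[
\E[D_\Gamma(p)D_\Gamma(p')]\to c(\Gamma)^2\,\E[\rho_u(p)\rho_u(p')]=c(\Gamma)^2e^{\alpha^2k_\infty(p-p')}.
\]
In the same way, $\E[D_\Gamma(p)\rho_t(p')]\to c(\Gamma)e^{\alpha^2k_t(p-p')}$ boundedly, for each fixed $t$. The right side of \eqref{e:two} is locally integrable because $d\geq3$. Hence
\[
\lim_{s\to\infty}\E\Big[\Big(\int_q(D_\Gamma-c(\Gamma)\rho_t)\Big)^2\Big]=c(\Gamma)^2\int_q\int_q\big(e^{\alpha^2k_\infty(p-p')}-e^{\alpha^2k_t(p-p')}\big)\,dp\,dp'.
\]
As $t\to\infty$, this tends to $0$ and $\int_q\rho_t\to M_\alpha(q)$ in $L^2(\P)$.
\end{proof}

\subsection{Cells of bounded eccentricity}

Let $\xi$ be a weight of any order, and define
\[
w(p):=e^{-\alpha s}\,\xi(x(p))/m(x(p)).
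\]
Fix $K>\sqrt d$. For a configuration $S'$ whose nearest point to the origin is $x$, put
\[
G(S'):=\frac{\xi(x)}{m(x)}\1_{\{\ec_x\leq K,\ e^{-1}<R_x\leq1\}},
\]
and put $G(\emptyset):=0$. The function $G$ is bounded. It depends only on $S'\cap\BB$, since a cell with $R_x\leq1$ is determined by the points within distance $2$ of $x$. Set
\[
w^K(p):=\int_{I_s}e^{2t-\alpha s}G(e^t(S-p))\,dt .
\]
By homogeneity, the same integral over $\R$ equals $w(p)\1_{\{\ec_{x(p)}\leq K\}}$. In particular $w^K\leq w$. On $\sG$ and for $p\in U_1$, only the scales $t\geq1$ contribute to that integral.

Let $\Gamma(\Lambda)$ be the mean of $G$ under a Poisson process with intensity $\Lambda$. Poisson processes with intensities $\Lambda$ and $\Lambda'$ can be coupled to differ with probability at most $|\Lambda-\Lambda'|(\BB)$. Thus
\begin{equation}\label{e:TV}
|\Gamma(\Lambda)-\Gamma(\Lambda')|\leq C\big(1\wedge|\Lambda-\Lambda'|(\BB)\big),
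\end{equation}
and $\Gamma$ is admissible. So is $\Gamma_\eta(\Lambda):=1\wedge\eta\Lambda(\BB)$ for each $\eta>0$. On $\Omega_N$, for $p\in U_1$ and $t\geq1$,
\begin{equation}\label{e:cond}
\E[G(e^t(S-p))\,|\,\sF]=\Gamma\big(e^{\gamma f(p+e^{-t}\cdot)}\Lambda_{p,t}\big)\leq C\,\Gamma_1(\Lambda_{p,t}).
\end{equation}
Lemma \ref{L:ren} with $u=0$ therefore gives
\begin{equation}\label{e:rem}
\E\Big[\int_{U_1}w^K;\,\Omega_N\Big]\leq C,\qquad
\E\Big[\int_{U_1}\big(w\1_{\{\ec_{x(\cdot)}\leq K\}}-w^K\big);\,\Omega_N\cap\sG\Big]\to0 .
\end{equation}
The constant $c_K:=c(\Gamma)$ is nondecreasing in $K$. It is positive, because $M_\gamma$ has full support and $G>0$ near the configuration made of the origin and the $2d$ points on the axes at distance $d^{-1/2}$ from it.

\begin{prop}\label{P:round}
For every cube $q$, $\int_qw^K\to c_K\mu_\alpha(q)$ in probability. Moreover, $w^K$ converges in energy to $c_K\mu_\alpha$.
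\end{prop}

\begin{proof}
We may assume that $q\subset U_1$, and we work on $\Omega_N$. Let $\hat w:=\E[w^K|\sF]$. Split $w^K(p)$ and $w^K(p')$ at $t=u+1$ as in the proof of Lemma \ref{L:LLN}. The parts with $t>u+1$ depend on $S$ in disjoint balls, so they are independent given $\sF$. Hence
\begin{equation}\label{e:cov}
\E[w^K(p)w^K(p')\,|\,\sF]\leq\hat w(p)\hat w(p')+Ce^{-\alpha s}|p-p'|^{-2}(\hat w(p)+\hat w(p')).
\end{equation}
By \eqref{e:cond}, $\hat w\leq CD_{\Gamma_1}$. It follows that $\E[(\int_q(w^K-\hat w))^2;\Omega_N]\leq Ce^{-\alpha s}$.

Next we freeze $f$. Let $\eta\in(0,1)$ and $a\in[-N-1,N+1]$ be rational, and let $q'$ be a cube in a dyadic subdivision of $q$. Consider the event that $|f-a|<\eta$ on the closure of $q'$. On this event, for large $s$, \eqref{e:TV} and \eqref{e:cond} give
\[
|\hat w-D_{\Gamma(e^{\gamma a}\cdot)}|\leq CD_{\Gamma_\eta}\quad\hbox{on }q'.
\]
By Lemma \ref{L:LLN} and \eqref{e:shift}, on the same event,
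\[
\Big|\int_{q'}\hat w-c_Ke^{\alpha a}M_\alpha(q')\Big|\leq C\eta^{\alpha/\gamma}M_\alpha(q')+o(1)\quad\hbox{in probability}.
\]
There are countably many triples $(\eta,a,q')$. Since $f$ is continuous, $q$ is a.s.\ a finite union of cubes $q'$ for which the event holds with some $a$. Summing over these cubes and letting $\eta\downarrow0$ proves the first assertion.

In particular, $\|\Pi_nw^K-c_K\Pi_n\mu_\alpha\|_{L^1(U_1)}\to0$ in probability for each $n$. It remains to bound $\|w^K-\Pi_nw^K\|_{-1}$. Let $w_j$ be the part of $w^K\1_{U_1}$ that comes from $t\in[j\log2,(j+1)\log2)$. For large $s$ it vanishes unless $n\leq j\leq Cs$. It is supported where $\dist(\cdot,S)\leq2^{-j}$, and it is at most $C4^je^{-\alpha s}$. By \eqref{e:rem}, \eqref{e:two} and \eqref{e:cov},
\[
\E[\|w_j\|_2^2;\Omega_N]\leq C4^je^{-\alpha s},\qquad
\E[\|\Pi_jw^K\|^2_{L^2(U_1)};\Omega_N]\leq C2^{\alpha^2j}+C4^je^{-\alpha s}.
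\]
Lemma \ref{L:moll} now yields
\[
\E\big[\|w^K-\Pi_nw^K\|_{-1};\,\Omega_N\cap\sG\big]\leq C2^{-(1-\alpha^2/2)n}+Cse^{-\alpha s/2}.
\]
As $\alpha^2<2$, the second assertion follows.
\end{proof}

\subsection{Cells of large eccentricity}

For later use we also consider a larger radius. Let $R^*_x$ be the supremum of those $r\leq1$ for which some open ball of radius $r$, centered within distance $2r$ of $x$, contains no point of $S$. Put $\ec^*_x:=R_x^*/r_x$. The open ball of radius $R_x$ centered at a farthest point of $\sC_x$ is empty. So on $\sG$ we have $R_x\leq R_x^*\leq\e$ for $x\in S\cap U_1$.

\begin{prop}\label{P:tail}
There is a constant $C$ such that the following hold for all $K\geq300$.
\begin{enumerate}
\item[\rm(i)] $\displaystyle\E\Big[\sum_{x\in S\cap U_1}(R^*_x)^{d-2}\1_{\{\ec^*_x>K\}};\,\Omega_N\Big]\leq CK^{-\kappa}e^{\alpha s}$.
\item[\rm(ii)] If $\gamma^2>2d/3$, then $\displaystyle\E\Big[\sum_{x\in S\cap U_1}R_x^{d-2}\1_{\{\ec_x>K,\,R_x\leq1\}};\,\Omega_N\Big]\leq\frac{CK^{-\kappa}e^{\alpha s}}{(\log K)^{5/4}}$.
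\end{enumerate}
\end{prop}

\begin{proof}
(i) Say that $x$ has type $(t,u)$ if $e^tR_x^*\in(10,20]$ and $e^{t+u}r_x\in(10,20]$. If $\ec_x^*>K$, the types of $x$ fill a set of area $(\log2)^2$, on which $t>2$ and $u>\log(K/2)>5$. Let $\mathcal A(p,t,u)$ be the event that $B(p,e^{-t-u})$ contains a point of $S\cap U_1$ of type $(t,u)$. The balls of radius $e^{-t-u}$ around such points are disjoint. So the sum in (i) is at most
\begin{equation}\label{e:count}
C\int_{\log(K/2)}^\infty du\int_2^\infty dt\;e^{2t+du}\int_{U_2}\1_{\mathcal A(p,t,u)}\,dp .
\end{equation}
We fix $p$ and drop it from the notation. By Lemma \ref{L:ren} with $u=0$, it suffices to show that
\begin{equation}\label{e:goal}
\P(\mathcal A\cap\Omega_N\,|\,\sF_t)\leq Ce^{-(d+\kappa)u}(1\wedge e^{\gamma V_t})e^{C\|\zeta_t\|}.
\end{equation}

Let $O_1:=B(0,1)$ and $O_2:=\{19<|y|<41\}$. Let $\sB$ be the family of unit balls centered at the points of a finite $1$-net of $\{9\leq|y|\leq41\}$. The nearest neighbor of $x$ is at distance $2r_x$. So on $\mathcal A$ both sets $p+e^{-t-u}O_i$ meet $S$. Also, the empty ball in the definition of $R_x^*$ contains $p+e^{-t}O$ for some $O\in\sB$. The first two sets lie in $B(p,e^{-t})$, and the third is at distance at least $8e^{-t}$ from $p$. Hence on $\Omega_N$,
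\begin{equation}\label{e:pois}
\P(\mathcal A\,|\,\sF)\leq C\big(1\wedge\Lambda_{t+u}(O_1)\Lambda_{t+u}(O_2)\big)\sum_{O\in\sB}e^{-c\Lambda_t(O)}.
\end{equation}
By (F1), the two factors are independent given $\sF_t$, and $M'_{t+u}(O_1)$ and $M'_{t+u}(O_2)$ are independent. By \eqref{e:scale} and Jensen's inequality, the mean of the first factor given $\sF_{t+u}$ is at most
\begin{equation}\label{e:first}
C(1\wedge e^{2\gamma V_{t+u}})\,e^{2\gamma\|\zeta_{t+u}\|}.
\end{equation}
Since $\theta\leq2\gamma$, we have $1\wedge e^{2\gamma y}\leq e^{\theta y}$. By \eqref{e:split} and (F3), the mean of the first factor given $\sF_t$ is thus at most
\[
Ce^{(\theta^2/2-\theta Q)u}e^{\theta V_t+C\|\zeta_t\|}=Ce^{-(d+\kappa)u}e^{\theta V_t+C\|\zeta_t\|}.
\]
By the negative moments in (F2), the mean of the second factor given $\sF_t$ is at most $C(1\wedge e^{-\theta V_t})e^{\theta\|\zeta_t\|}$. As $\theta>\gamma$, this proves \eqref{e:goal}.

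(ii) Now $\theta=Q<2\gamma$. Define the types with $R_x$ in place of $R^*_x$. It suffices to prove \eqref{e:goal} with an extra factor $u^{-5/4}$.

There is a unit vector $n$ such that $B(x+R_xn,R_x)$ is empty. This ball contains $B(x+rn,r)$ for all $r\leq10e^{-t}$. Choose $O\in\sB$ centered within distance $1$ of $10n$. Then $p+e^{-t-i}O$ is empty for every integer $0\leq i\leq u-4$. So in \eqref{e:pois} we may replace $e^{-c\Lambda_t(O)}$ by
\[
\Xi:=\exp\Big(-c\max_{0\leq i\leq u-4}\Lambda_{t+i}(O)\Big).
\]
Given $\sF_{t+u}$, the first factor of \eqref{e:pois} is independent of $\Xi$, so we may replace it by \eqref{e:first}. We have $1\wedge e^{2\gamma y}\leq e^{Qy-\eta|y|}$, where $\eta:=Q\wedge(2\gamma-Q)>0$. Let $\tilde\E$ denote expectation given $\sF_t$ with the weight $e^{Q(H_{t+u}(p)-H_t(p))-Q^2u/2}$. By H\"older's inequality, the contribution of $O$ is at most
\begin{equation}\label{e:hold}
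Ce^{-(d+\kappa)u}e^{QV_t}\;\tilde\E\big[e^{20\gamma\|\zeta_{t+u}\|}\Xi\big]^{1/10}\;\tilde\E\big[e^{-\eta|V_{t+u}|}\Xi\big]^{9/10}.
\end{equation}
Under this weight, $V_{t+\cdot}$ is a standard Brownian motion on $[0,u]$. Moreover, by \eqref{e:scale} and \eqref{e:split},
\[
\Lambda_{t+i}(O)\geq e^{\gamma(V_{t+i}-\|\zeta_t\|)}\,\Upsilon_i,\qquad\hbox{where }\Upsilon_i:=e^{-\gamma\|\zeta'_{0,i}\|}M'_{t+i}(O).
\]
The weight shifts $\zeta'_{0,i}$ by a bounded function and can only increase $M'_{t+i}$. So each negative moment of $\Upsilon_i$ is bounded uniformly in $i$ and $u$. Taking $i=0$, we see that $\tilde\E[e^{20\gamma\|\zeta_{t+u}\|}\Xi]^{1/10}\leq C(1\wedge e^{-(Q+1)V_t})e^{C\|\zeta_t\|}$.

Outside an event of weighted probability $Cu^{-2}$, we have $\Upsilon_i\geq1/u$ for all $i$. Then $\Xi\leq e^{-cu}$, unless $V_{t+i}\leq a:=\|\zeta_t\|+(2/\gamma)\log u$ for all $i\leq u-4$. We use the ballot estimate \cite[Appendix A]{Shi}: for $a_1,a_2\geq0$, a standard Gaussian random walk started at $a_1$ stays nonnegative for $j$ steps and ends in $[a_2,a_2+1]$ with probability at most $C(1+a_1)(1+a_2)j^{-3/2}$. Applying it to $a-V_{t+i}$ with $j=\lfloor u\rfloor-4$, we get
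\[
\tilde\E\big[e^{-\eta|V_{t+u}|}\Xi\big]\leq C(1+a+|V_t|)(1+a)u^{-3/2}.
\]
Insert the two bounds in \eqref{e:hold}. Since $Q>\gamma$ and $\frac32\cdot\frac9{10}>\frac54$, we obtain \eqref{e:goal} with the extra factor $u^{-5/4}$.
\end{proof}

\subsection{Convergence of the time-changed walks}

\begin{proof}[Proof of Theorem \ref{T3}]
Sum Proposition \ref{P:tail}, with $L+1$ in place of $L$, over dyadic ranges of the eccentricity. We use part (i) if $\beta<\kappa$ and part (ii) if $\beta=\kappa$. Together with \eqref{e:rem}, this gives
\begin{equation}\label{e:UI}
\lim_{K\to\infty}\limsup_{\lambda\to\infty}\E\Big[\int_{U_1}(w-w^K);\,\Omega_N\cap\sG\Big]=0 .
\end{equation}
For $K'>K$, the variable $(c_{K'}-c_K)\mu_\alpha(U_1)$ is the limit in probability of $\int_{U_1}(w^{K'}-w^K)\leq\int_{U_1}(w-w^K)$. Hence $c_K$ increases to a limit $c_\infty\in(0,\infty)$. Since
\[
\tn{w-c_\infty\Pi_n\mu_\alpha}\leq\int_{U_1}(w-w^K)+\tn{w^K-c_K\Pi_n\mu_\alpha}+(c_\infty-c_K)\mu_\alpha(U_1),
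\]
Proposition \ref{P:round} shows that $w$ converges in energy to $c_\infty\mu_\alpha$. Also, $\int_{U_1}w$ is tight.

For $\eta>0$, the events $\{A^w_{\delta\wedge\sigma_z}>\eta\}$ are local. On $\sG$, Lemma \ref{L:KV} gives
\[
\int_{[0,1]^d}P_{x(z)}(A^w_{\delta\wedge\sigma_z}>\eta)\,dz\leq1\wedge\frac\delta\eta\int_{U_1}w .
\]
We apply Lemma \ref{L:start}, and use $Y\Rightarrow W$ to discard the event $\{\sigma_z\leq\delta\}$. This shows that for every fixed $z$, $A^w_\delta\to0$ in probability as $\lambda\to\infty$ and then $\delta\downarrow0$. So Proposition \ref{P:AF} yields $(Y,A^w)\Rightarrow(W,c_\infty F)$.

As $W$ is continuous and $F$ is a homeomorphism of $[0,\infty)$, inversion and composition are continuous at the limit. Hence $Y\circ(A^w)^{-1}\Rightarrow Z_{\cdot/c_\infty}$. The process on the left has jump chain $X$ and exponential holding times of mean $2\lambda^{-\alpha/\gamma}\xi(x)/\pi(x)$. It is therefore $X^\xi_{\lambda^{\alpha/\gamma}t/2}$, and the theorem holds with $c=c_\infty/2$.
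\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
The weight $\pi$ has order $1$. If $\gamma<\gamma_*$, then $\kappa>1$. If $d\geq4$ and $\gamma=\gamma_*$, then $\kappa=1$ and $\gamma^2>2d/3$. In both cases Theorem \ref{T3} applies to $X^\pi$. This process is $X$ run with an independent Poisson clock of rate one. The law of large numbers for that clock finishes the proof.
\end{proof}

\section{Trapping beyond the threshold}\label{S5}

In this section $\gamma\geq\gamma_*$. Thus $\gamma\geq\sqrt2$ and $\kappa=Q^2/2-d\leq1$.

\subsection{Lower bound for the exit time}

Fix $0<b<b'<\alpha/(\gamma\kappa)$ and a small $\delta>0$. Put $u:=\gamma b's$, so that $e^u=\lambda^{b'}$. Let $\sB'$ be a maximal family of disjoint unit balls centered on $\partial B(0,20)$. We say that a configuration is a \emph{trap} if it meets every ball of $\sB'$ and has exactly two points $x,x'$ in $B(0,10)$, both in $B(0,1)$, with $|x-x'|\leq2e^{-u}$.

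In a trap, $B(0,4)\subset\sC_x\cup\sC_{x'}\subset B(0,20)$. The face $\sC_{xx'}$ contains a disk of radius $3$, so $a(x,x')\geq ce^u$. All other points are at distance at least $9$ from $x$ and $x'$, so the other edges at $x$ and $x'$ have total conductance at most $C$. Ratios of conductances are invariant under dilations. Therefore, in any dilated and translated trap, the walk started at $x$ or $x'$ satisfies
\begin{equation}\label{e:stay}
P\big(X_n\in\{x,x'\}\hbox{ for all }n\leq\lambda^b\big)\geq1-C\lambda^{b-b'}.
\end{equation}

\begin{lemma}\label{L:trap}
Call a measure $M$ \emph{suitable} if $M(B(0,10))\leq e^{\delta s}$, if $M(O)\geq e^{-\delta s}$ for all $O\in\sB'$, and if some ball of radius $e^{-u}$ in $B(0,1)$ has mass at least $e^{-\delta s}$. For large $s$,
\[
\mathsf p_1:=\P(M_\gamma\hbox{ is suitable})\geq e^{-\kappa u-3\delta s}.
\]
\end{lemma}

\begin{proof}
Choose at least $ce^{du}$ disjoint balls $B(y,e^{-u})\subset B(0,1)$. Let $\mathcal A_y$ be the event that the three conditions hold, the last one with the ball $B(y,e^{-u})$. At most $e^{2\delta s}$ of these events can occur together, so $\mathsf p_1\geq e^{-2\delta s}\sum_y\P(\mathcal A_y)$.

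Let $\tilde\P$ have density $e^{QH_u(y)-Q^2u/2}$. Under $\tilde\P$, the measure $M_\gamma$ has the law that $\tilde M:=e^{\gamma Qk_u(\cdot-y)}M_\gamma$ has under $\P$. By \eqref{e:k}, we have $\tilde M\geq M_\gamma$ and
\[
\tilde M(B(y,e^{-u}))\geq ce^{\gamma Qu}M_\gamma(B(y,e^{-u})),\qquad
\tilde M(B(0,10))\leq C\sum_{0\leq i\leq u}e^{\gamma Qi}M_\gamma(B(y,11e^{-i})).
\]
For $a\in(0,1)$, (F2) then gives
\[
\E\big[\tilde M(B(y,e^{-u}))^{-a}\big]+\E\big[\tilde M(B(0,10))^a\big]\leq C(1+u)e^{\gamma^2a^2u/2}.
\]
Since $u/s$ is constant, we can fix $a$ with $\gamma^2au\leq\delta s$. By Markov's inequality, $\tilde\P(\mathcal A_y)\to1$ uniformly in $y$. Also $\tilde\P(H_u(y)\leq Qu+u^{2/3})\to1$. Hence $\P(\mathcal A_y)\geq\frac12e^{-Q^2u/2-Qu^{2/3}}$ for large $s$, and the lemma follows.
\end{proof}

\begin{prop}\label{P:low}
For $b<\alpha/(\gamma\kappa)$, we have $T_\lambda\geq\lambda^b$ with probability tending to $1$.
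\end{prop}

\begin{proof}
We construct a function that is carried by traps and converges in energy to $M_\alpha$. Let $j:=\lceil(1+3\delta)s/(v\log2)\rceil$, and define $\ell$ and $t$ by $\ell=2^{-j}=e^{-t}$. Consider the dyadic cubes $q$ of side $128\ell$, with centers $p_q$. Call $q$ \emph{favorable} if $-4\delta s\leq V_t\leq-2\delta s$ on $q$. If $\P$ is weighted by $\rho_t(p)$ with $p\in q$, then by (F3) we have $V_t=-3\delta s+O(\sqrt s)$ on $q$, in probability. Hence
\begin{equation}\label{e:fav}
\sup_{p\in q}\E[\rho_t(p);\ q\hbox{ is not favorable}]\to0 .
\end{equation}

Call $q$ \emph{active} if it is favorable and $M'_{p_q,t}$ is suitable. Let $\mathsf p(q)$ be the probability given $\sF$ that $e^t(S-p_q)$ is a trap. Suppose that $\Omega_N$ holds and that $q\subset U_1$ is active. By \eqref{e:scale}, the intensity of $e^t(S-p_q)$ gives mass at most $Ce^{(1-2\gamma)\delta s}\leq1$ to $B(0,10)$. It gives mass at least $ce^{-(4\gamma+1)\delta s}$ to each ball of $\sB'$ and to some ball of radius $e^{-u}$ in $B(0,1)$. Thus for large $s$,
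\begin{equation}\label{e:p2}
\mathsf p(q)\geq\mathsf p_2:=e^{-C_1\delta s},
\end{equation}
where $C_1$ depends only on $d$ and $\gamma$. Since $\kappa\gamma b'<\alpha$, by Lemma \ref{L:trap} we can fix $\delta$ so small that
\[
\vartheta:=e^{-\alpha s}/(\mathsf p_1\mathsf p_2)\leq e^{-cs}.
\]

We now thin the traps, using independent coins. If $q$ is not active, set $\chi_q:=0$. If $q$ is active and $\mathsf p(q)\geq\mathsf p_2$, let $\chi_q$ be the indicator that $e^t(S-p_q)$ is a trap and a coin of bias $\mathsf p_2/\mathsf p(q)$ shows heads. If $q$ is active and $\mathsf p(q)<\mathsf p_2$, let $\chi_q$ be a coin of bias $\mathsf p_2$. By \eqref{e:p2}, the last case does not occur in $U_1$ on $\Omega_N$. Given $\sF$, the $\chi_q$ are independent, with mean $\mathsf p_2$ on active cubes. By (F1), given $\sF_t$ they are independent, with mean $\mathsf p_1\mathsf p_2$ on favorable cubes. Define
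\[
w:=\sum_q\frac{\chi_q}{\mathsf p_1\mathsf p_2}\Big(\int_q\rho_t\Big)\frac{\1_{B(p_q,4\ell)}}{|B(p_q,4\ell)|}.
\]
By \eqref{e:scale}, $\rho_t\leq\ell^{-2}e^{-\alpha s}$ on favorable cubes. So $w\leq C\vartheta\ell^{-2}$, and $\E\|w\|_{L^2(U_1)}^2\leq C\vartheta4^j$.

Let $q_0$ be a dyadic cube of side $2^{-i}\geq128\ell$. Given $\sF_t$, the mean of $\int_{q_0}w$ is the integral of $\rho_t$ over the favorable cubes in $q_0$, and its variance is at most $C\vartheta\ell^{d-2}\int_{q_0}\rho_t$. With \eqref{e:fav}, this shows that $\int_{q_0}w\to M_\alpha(q_0)$ in probability for fixed $q_0$. With \eqref{e:L2}, it shows that
\[
\E\|\Pi_iw\|^2_{L^2(U_1)}\leq C2^{\alpha^2i}+C\vartheta4^i .
\]
The last bound also holds for $j-7<i\leq j$, by the bound on $\|w\|_{L^2(U_1)}$. On $\Omega_N$, the function $w\1_{U_1}$ is supported within distance $5\ell$ of $S$. Lemma \ref{L:moll} gives
\[
\E\big[\|w-\Pi_nw\|_{-1};\,\Omega_N\cap\sG\big]\leq C2^{-(1-\alpha^2/2)n}+Cs\vartheta^{1/2}.
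\]
Hence $w$ converges in energy to $M_\alpha$.

Fix a small $t_0>0$. The functional $F^{M_\alpha}$ is strictly increasing. By Proposition \ref{P:AF}, $A^w_{t_0}>A^w_{t_0/2}$ with probability tending to $1$. If $t_0$ is small, $Y$ also stays in $B(z,1/8)$ up to time $t_0$ with probability close to $1$. On $\Omega_N\cap\sG$, the cell average $\bar w$ vanishes on $S\cap U$ except at the central pairs of traps. So with probability tending to $1$, the walk visits such a pair before it leaves $B(z,1/8)$. The strong Markov property and \eqref{e:stay} finish the proof.
\end{proof}

\subsection{Upper bound for the exit time}

\begin{prop}\label{P:up}
For $b>\alpha/(\gamma\kappa)$, we have $T_\lambda\leq\lambda^b$ with probability tending to $1$.
\end{prop}

\begin{proof}
We work on $\Omega_N\cap\sG$. Put $K:=\lambda^b$ and fix a time $t$.

For $x\in S\cap U$, let $\varphi_x(y):=(1-|y-x|/R_x^*)_+$ for $y\in S$. Every $y\in S\cap B(x,R_x^*)$ has $R_y\leq R_x^*$. Otherwise the empty ball of radius $R_y$ centered at a farthest point of $\sC_y$ would contradict the definition of $R_x^*$. So the cells of these points lie in $B(x,2R^*_x)$, and \eqref{e:div} gives $\sE_1(\varphi_x)\leq C(R_x^*)^{d-2}$. By the standard bound for hitting probabilities in terms of the $1$-capacity \cite[Chapter 4]{FOT},
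\[
P_m(Y\hbox{ visits }x\hbox{ by time }t\wedge\tau)\leq e^t\sE_1(\varphi_x)\leq Ce^t(R_x^*)^{d-2}.
\]
By Proposition \ref{P:tail}(i), the $P_m$-measure of the paths that visit a point $x\in U$ with $\ec_x^*>K$ by time $t\wedge\tau$ has mean at most $CK^{-\kappa}e^{\alpha s}$. This tends to $0$.

By \eqref{e:sub}, the $P_m$-integral of the number of jumps made from the other points up to time $t\wedge\tau$ is at most $t\sum_{x\in S\cap U}\pi(x)\1_{\{\ec^*_x\leq K\}}$. For $\ec_x^*\leq300$ we use \eqref{e:rem} with $\xi=\pi$. For the rest we sum Proposition \ref{P:tail}(i) over dyadic ranges. As $\kappa\leq1$, the mean of the sum is at most $Ce^{\alpha s}K^{1-\kappa}\log K=o(\lambda^b)$.

By Markov's inequality, Lemma \ref{L:start} applies to the local events that $Y$ makes more than $\lambda^b$ jumps by time $t\wedge\sigma_z$. So their probability tends to $0$ for every $z$. Finally, $\sigma_z$ is tight because $Y\Rightarrow W$, and we let $t\to\infty$.
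\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Part (i) follows from Propositions \ref{P:low} and \ref{P:up}.

For (ii), suppose that $\{X_{\lfloor b_\lambda t\rfloor};t\geq0\}\Rightarrow Z$. The exit time from a ball is continuous at almost every path of $Z$. So $T_\lambda/b_\lambda\Rightarrow T_Z$, where $T_Z\in(0,\infty)$ is the exit time of $Z$ from $B(z,1/4)$.

For a finite measure $\Lambda$ on $B(z,1/2)$, sample a Poisson process with intensity $\Lambda$. On the event $\sM_z$, let $T$ be the exit time from $B(z,1/4)$ of the corresponding chain. Define
\[
\mathfrak m(\Lambda):=\inf\{a>0:\ E[e^{-T/a};\sM_z]\geq1/2\},
\]
where $E$ averages over the points and the chain. Let $\mathfrak m_\infty(\mu_\alpha)\in(0,\infty)$ be the unique $a$ for which the mean of $e^{-T_Z/a}$ given $h$ is $1/2$. It depends only on the restriction of $\mu_\alpha$ to $B(z,1/2)$, and it is homogeneous of degree one in $\mu_\alpha$. The Laplace transforms converge, so
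\[
\mathfrak m(\lambda\mu_\gamma)/b_\lambda\to\mathfrak m_\infty(\mu_\alpha)\quad\hbox{in probability}.
\]
This statement concerns only the field in $B(z,1/2)$. By Lemma \ref{L:equiv}, it remains true when $\gamma^{-1}\log2$ is added to $h$. Thus
\[
\mathfrak m(2\lambda\mu_\gamma)/b_\lambda\to2^{\alpha/\gamma}\,\mathfrak m_\infty(\mu_\alpha)\quad\hbox{in probability}.
\]
Comparing the two limits, we get $b_{2\lambda}/b_\lambda\to2^{\alpha/\gamma}$. Hence $b_\lambda=\lambda^{\alpha/\gamma+o(1)}$ along $\lambda=2^n$, and so $\log T_\lambda/\log\lambda\to\alpha/\gamma$ in probability along this sequence. Since $\kappa<1$ for $\gamma>\gamma_*$, this contradicts (i).
\end{proof}

\end{document}
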